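# Light banyans in minor-free graphs, with efficient approximation schemes for Steiner forest and survivable network design

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an edge-weighted $K_r$-minor-free graph with terminal set $T$. We construct a subgraph that preserves, within a factor $1+\varepsilon$, the Steiner tree cost of *every* subset of $T$. Its weight is $O_{r,\varepsilon}(1)$ times that of a minimum Steiner tree of $T$. This gives the first PTAS for Steiner forest in minor-free graphs, and the scheme is deterministic and efficient. We obtain such schemes also for Steiner tree, prize-collecting Steiner tree, and $\{0,\dots,R\}$-edge-connectivity with edge duplication, for every fixed $R$. The last result is new for $R\ge4$ even in planar graphs. The proof extends Le's principle that sparse single-scale oracles give light spanners from distances to Steiner trees.

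## 1. Introduction

The input graph $G=(V,E)$ is undirected and connected. It has positive rational edge weights $w$ and shortest-path metric $d$. For a subgraph $H$, let $\operatorname{st}_H(S)$ be the least weight of a connected subgraph of $H$ containing $S$, and write $\operatorname{st}=\operatorname{st}_G$.

Following the terminology of [RS98], a subgraph $H$ is a **$(1+\varepsilon)$-banyan** for $T\subseteq V$ if
$$\operatorname{st}_H(S)\le(1+\varepsilon)\operatorname{st}(S)\qquad\text{for all }S\subseteq T.$$
Its **lightness** is $w(H)/\operatorname{st}(T)$. If the inequality is required only for $|S|=2$, then $H$ is a **subset $(1+\varepsilon)$-spanner**.

Fix $r\ge4$. We call an algorithm **efficient** if it is deterministic and runs in time $g\cdot N^{c}$. Here $N$ is the input length, $c$ depends only on $r$, and $g$ depends only on $r$ and the stated parameters, such as $\varepsilon$ and $R$.

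### Previous results

**Planar and bounded-genus graphs.** Steiner tree has an efficient PTAS [BKM09, BDT14]. Steiner forest has a PTAS [BHM11], which was made efficient for planar graphs in [EKM12]. These results rest on light subgraphs built from a surface embedding.

**Minor-free graphs.** Le [Le20] constructed subset spanners of logarithmic lightness and obtained a PTAS for subset TSP. Cohen-Addad, Filtser, Klein and Le [CFKL20] made the lightness constant. These spanners preserve distances, not Steiner trees. Feldmann and Lampis [FL24] left the existence of light banyans open even for graphs of bounded treewidth.

Cohen-Addad [C22] gave a quasi-polynomial scheme for Steiner tree. Very recently, Le [Le26] embedded minor-free graphs into treewidth $O_r(\varepsilon^{-1}\log n)$ with expected distortion $1+\varepsilon$. This gives randomized schemes with running time $n^{O_r(1/\varepsilon)}$ for Steiner tree and its prize-collecting variant.

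Steiner forest, however, is NP-hard already at treewidth 3. Combining that embedding with the treewidth algorithm of [FL24] gives only quasi-polynomial time. To our knowledge, no PTAS for Steiner forest in minor-free graphs was known.

**Higher connectivity.** In *$\{0,\dots,R\}$-edge-connectivity*, each vertex has a requirement $\operatorname{req}(v)\in\{0,\dots,R\}$. We seek a lightest multiset of edges containing $\min(\operatorname{req}(u),\operatorname{req}(v))$ edge-disjoint $u$–$v$ paths for all $u\ne v$. In planar graphs, approximation schemes were known for $R=2$ [BK16] and $R=3$ [BZ17].

### New results

**Theorem 1.** Given a $K_r$-minor-free graph $G$, terminals $T$ and $\varepsilon\in(0,1)$, one can efficiently compute a $(1+\varepsilon)$-banyan for $T$ of lightness at most $\beta(r,\varepsilon)=\exp\big(O_r(2^{O(1/\varepsilon)})\big)$.

**Theorem 2.** On $K_r$-minor-free graphs, each of the following problems has an efficient $(1+\varepsilon)$-approximation algorithm for every $\varepsilon>0$:

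1. Steiner forest, and hence Steiner tree;
2. $\{0,\dots,R\}$-edge-connectivity, for every fixed $R$;
3. prize-collecting Steiner tree.

We do not optimize the dependence on $\varepsilon$. For Steiner forest, the factor $g$ is triply exponential in $1/\varepsilon$.

### Method and credit

The key idea of [Le20] is to reduce lightness to a single-scale problem. Given a set $Y$ and a scale $L$, an *oracle* must preserve the distances of order $L$ within $Y$, using weight $O(|Y|L)$. We carry this idea over to Steiner trees in two steps.

First, we build an oracle for Steiner trees on at most $k$ terminals (Section 3). It combines shortcut partitions with weak colouring orders. Such orders on low-diameter partitions also appear in [BP25]. Our argument is a metric relative of the tree closure lemma for unweighted sparse graphs in [EKMPS19].

Second, we reduce banyans to this oracle, in any graph (Sections 4 and 5). Querying a net of $T$ at every scale would lose a logarithmic factor. We query only where $T$ does not look like a subset of a line, and we show that these places have small total size over all scales. Everywhere else, preserving distances is enough. Our potential function is a static form of the cluster credits of [CW16, BLW17, Le20]. The distinction between straight and bent places is in the spirit of Jones's travelling salesman theorem [J90].

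## 2. Tools for Theorem 1

**(F1) Subset spanners** [CFKL20, Theorem 1]. In a $K_r$-minor-free graph, a subset $(1+\varepsilon)$-spanner of lightness $O_r(\operatorname{poly}(1/\varepsilon))$ can be computed in polynomial time.

**(F2) Shortcut partitions** [CCLMST24, Definition 1.1 and Theorem 1.2]. There is an integer $c_r$ with the following property. Given a $K_r$-minor-free graph $G$ and $\Delta>0$, one can partition $V$ in polynomial time into connected *clusters* of diameter at most $\Delta$. Let $Q$ be the unweighted graph obtained by contracting the clusters, and let $[v]$ be the cluster of $v$. For all $u,v$, the graph $Q$ has a path from $[u]$ to $[v]$ with at most $c_r\lceil d(u,v)/\Delta\rceil$ edges, all of whose clusters meet a shortest $u$–$v$ path of $G$. (If $\Delta\ge\operatorname{diam}G$, take a single cluster.)

**(F3) Weak colouring orders** [HOQRS17]. Fix an integer $q\ge1$ and a linear order $\prec$ on the vertices of a graph $Q$. Let $W(x)$ be the set of vertices $y$ such that some walk from $x$ to $y$ with at most $q$ edges has $y$ as its least vertex. Note that $x\in W(x)$. If $Q$ is $K_r$-minor-free, one can construct in polynomial time an order such that, for all $x$,
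$$|W(x)|\le\omega:=\binom{q+r-2}{r-2}(r-3)(2q+1).$$

**(F4) Restricted Steiner trees** [BD97]. For every $S\subseteq V$ and integer $t\ge1$, there are sets $S_1,\dots,S_m\subseteq S$ of size at most $2^t$ that form a connected hypergraph on $S$ and satisfy $\sum_j\operatorname{st}(S_j)\le(1+1/t)\operatorname{st}(S)$.

We also use that a minimum Steiner tree on $k$ terminals can be found in time $3^kN^{O(1)}$ [DW71].

## 3. A sparse Steiner oracle

**Definition.** A **$(k,\varepsilon)$-Steiner oracle of sparsity $\sigma$** takes $Y\subseteq V$ and $L>0$. It returns a subgraph $O=O(Y,L)$ containing $Y$ such that

- $w(O)\le\sigma|Y|L$, and
- $\operatorname{st}_O(S)\le\operatorname{st}(S)+\varepsilon L$ for every $S\subseteq Y$ with $|S|\le k$ and $\operatorname{st}(S)\le L$.

For $k=2$ this is essentially the spanner oracle of [Le20].

**Lemma 3.** For $k\ge2$ and $\varepsilon\in(0,1)$, every $K_r$-minor-free graph has an efficient $(k,\varepsilon)$-Steiner oracle of sparsity $(k/\varepsilon)^{O_r(k)}$.

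*Proof.* **Construction.** Put
$$\Delta=\frac{\varepsilon L}{9k},\qquad h=c_r\lceil 9k/\varepsilon\rceil,\qquad q=2kh.$$
Take the partition of (F2), and choose an arbitrary *centre* in each cluster. The graph $Q$ is a minor of $G$, so (F3) gives an order $\prec$ on it with $\omega=(k/\varepsilon)^{O_r(1)}$. Let $A=\bigcup_{y\in Y}W([y])$. The output $O$ is the union of the following subgraphs:

- For each $y\in Y$, a shortest path from $y$ to the centre of $[y]$.
- For each $a\in A$ and each nonempty $B\subseteq W(a)$ with $|B|\le k$, a minimum Steiner tree in $G$ on the centres of $B$, provided its weight is at most $2L$.

We have $|A|\le\omega|Y|$, and each $a$ gives at most $\omega^k$ sets $B$. The construction is therefore efficient, and
$$w(O)\le|Y|\Delta+2L\,\omega^{k+1}|Y|\le3\omega^{k+1}|Y|L.$$

**A labelled tree.** Let $S\subseteq Y$ with $2\le|S|\le k$ and $\operatorname{st}(S)\le L$. Take a minimum Steiner tree of $S$ and suppress its degree-two vertices outside $S$. The resulting tree $Z_0$ has all its leaves in $S$ and fewer than $2k$ edges. It satisfies $\sum_{uv\in E(Z_0)}d(u,v)\le\operatorname{st}(S)$.

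Give each node $u$ of $Z_0$ the label $\ell(u)=[u]$. For each edge $uv$, let $\Pi_{uv}$ be the path in $Q$ given by (F2). It has at most $h$ edges. Subdivide $uv$ by a new node, labelled with the least cluster of $\Pi_{uv}$. Call the resulting tree $Z$.

Each edge of $Z$ corresponds to a subpath of some $\Pi_{uv}$ whose least cluster is at an end. So each path of $Z$ gives a walk in $Q$ with at most $q$ edges, whose least cluster is the least label on the path. Hence:

$(*)$ If $\ell(z')$ is the least label on the $z$–$z'$ path of $Z$, then $\ell(z')\in W(\ell(z))$.

Define the *length* of an edge of $Z$ as the distance in $G$ between the centres of its two labels. The label of the node subdividing $uv$ meets a shortest $u$–$v$ path. Therefore the two edges replacing $uv$ have total length at most $d(u,v)+4\Delta$, and
$$\operatorname{length}(Z)\le\operatorname{st}(S)+8k\Delta\le2L.$$

**Cutting the tree.** *Mark* a node $z$ if, for some $s\in S$, the label $\ell(z)$ is least on the $s$–$z$ path of $Z$. Ties are allowed. Every node of $S$ is marked, and by $(*)$ every marked node has its label in $A$.

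Cut $Z$ at its marked nodes. This partitions its edges into subtrees, called *pieces*, whose leaves are marked and whose inner nodes are unmarked. Each piece has at most $k$ leaves, because $Z$ does.

We claim that in a piece, every inner node has a strictly larger label than every leaf. Otherwise, let $z$ be an inner node of least label, and let $b$ be a leaf with $\ell(z)\preceq\ell(b)$. Let $s\in S$ witness that $b$ is marked. No label on the $s$–$b$ path or on the $b$–$z$ path is smaller than $\ell(z)$. The $s$–$z$ path lies in the union of these two paths, so $z$ is marked. This is a contradiction.

Now fix a piece, and let $b^*$ be a leaf of it with largest label. By the claim, for every leaf $b$, the label $\ell(b)$ is least on the $b^*$–$b$ path. By $(*)$, the set $B$ of leaf labels lies in $W(\ell(b^*))$, and $\ell(b^*)\in A$. The centres of $B$ can be connected in $G$ at cost at most the length of the piece, which is at most $2L$. So $O$ contains a tree on these centres whose weight is at most the length of the piece.

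The trees of pieces that share a marked node share the centre of its label. Their union is therefore connected, and it contains the centre of $[s]$ for each $s\in S$. Adding the paths from $S$ to these centres gives
$$\operatorname{st}_O(S)\le\operatorname{length}(Z)+k\Delta\le\operatorname{st}(S)+\varepsilon L.\qquad\blacksquare$$

## 4. There are few bent places

In this section $G$ is an arbitrary graph. Fix $\eta\in(0,1)$. For $x\in T$, write $B(x,L)=\{t\in T:d(x,t)\le L\}$.

Call $x$ **$L$-straight** if there is $p\in B(x,L)$ such that
$$d(u,v)\le|d(p,u)-d(p,v)|+18\eta L\qquad\text{for all }u,v\in B(x,L).\tag{1}$$
Otherwise call $x$ **$L$-bent**. This can be tested in polynomial time. If $x$ is $L$-bent, then some terminal of $B(x,L)$ is farther than $9\eta L$ from $x$, since otherwise (1) holds trivially.

**Lemma 4.** Let $\Gamma$ be a subset 2-spanner for $T$, and let $I$ be a finite set of integers. For each $i\in I$, let $N_i$ be a set of $2^i$-bent terminals with pairwise distances greater than $3\eta2^i$. Then
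$$\sum_{i\in I}2^i|N_i|\le19\,\eta^{-2}\,\lceil\log_2(18/\eta)\rceil\,w(\Gamma).$$

*Proof.* **The potential.** For the analysis only, subdivide the edges of $G$ so that each has weight at most $\rho_0=\eta2^{\min I}$. Extend $d$ to the new vertices. Distances between the old vertices do not change.

For a nonempty set $P\subseteq E(\Gamma)$, let $V(P)$ be the set of ends of its edges. Let $\operatorname{diam}P$ be the diameter of $V(P)$ in the metric $d$. For $\rho\ge\rho_0$, define
$$\Phi(\rho)=\min\Big\{\sum_{P\in\mathcal P}\operatorname{diam}P\;:\;\mathcal P\text{ partitions }E(\Gamma)\text{ into parts of diameter}\le\rho\Big\}.$$
The parts need not be connected. The function $\Phi$ is nonnegative and nonincreasing. The partition into single edges shows that $\Phi\le w(\Gamma)$.

Fix $i\in I$, and write
$$L=2^i,\qquad\rho=\eta L,\qquad\delta_i=\Phi(\rho)-\Phi(18L).$$
We will prove
$$L|N_i|\le19\eta^{-2}\delta_i.\tag{2}$$
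This implies the lemma. Indeed, with $t=\lceil\log_2(18/\eta)\rceil$ we have $\delta_i\le\Phi(\eta2^i)-\Phi(\eta2^{i+t})$. In the sum over $i$, each difference $\Phi(\eta2^j)-\Phi(\eta2^{j+1})$ is counted at most $t$ times. So $\sum_i\delta_i\le t\,w(\Gamma)$.

**Families of parts.** Let $\mathcal P$ attain $\Phi(\rho)$. For $\mathcal A\subseteq\mathcal P$, put $\mu(\mathcal A)=\sum_{P\in\mathcal A}\operatorname{diam}P$. Let $V(\mathcal A)$ and $\operatorname{diam}\mathcal A$ refer to the union of its parts.

Call $\mathcal A$ *linked* if the intersection graph of the sets $V(P)$, $P\in\mathcal A$, is connected. In that case any $a,b\in V(\mathcal A)$ are joined by a *chain*. This consists of distinct parts $P_1,\dots,P_m\in\mathcal A$ and vertices $a=x_0,x_1,\dots,x_m=b$ with $x_{j-1},x_j\in V(P_j)$. In particular, a linked family satisfies $\operatorname{diam}\mathcal A\le\mu(\mathcal A)$.

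For $x\in N_i$, choose a shortest path in $\Gamma$ from $x$ to each terminal of $B(x,L)$. Let $U_x$ be the union of these paths, and let $\mathcal A_x$ be the family of parts that contain an edge of $U_x$. This family is nonempty and linked. The set $V(\mathcal A_x)$ contains $B(x,L)$ and lies within distance $2L+\rho\le3L$ of $x$.

**Step 1: $\mu(\mathcal A_x)>\operatorname{diam}\mathcal A_x+\rho$ for every $x\in N_i$.**

Suppose not. Choose $a,b\in V(\mathcal A_x)$ with $d(a,b)=D:=\operatorname{diam}\mathcal A_x$, and take a chain from $a$ to $b$. Then
$$D\le\sum_jd(x_{j-1},x_j)\le\sum_j\operatorname{diam}P_j\le\mu(\mathcal A_x)\le D+\rho.$$
So the parts of $\mathcal A_x$ outside the chain have total diameter at most $\rho$. Since $\mathcal A_x$ is linked, every vertex of $V(\mathcal A_x)$ is within $\rho$ of some $V(P_j)$. It is therefore within $2\rho$ of some $x_j$.

Let $f=d(a,\cdot)$. For $j\le l$, the triangle inequality gives
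$$f(x_j)+d(x_j,x_l)+d(x_l,b)\le D+\rho\le f(x_l)+d(x_l,b)+\rho.$$
Hence $d(x_j,x_l)\le|f(x_j)-f(x_l)|+\rho$. Since $f$ is 1-Lipschitz, it follows that
$$d(u,v)\le|f(u)-f(v)|+9\rho\qquad\text{for all }u,v\in V(\mathcal A_x).\tag{3}$$

Let $p$ minimize $f$ on $B(x,L)$. For $u\in B(x,L)$, the Lipschitz property and (3) give
$$0\le d(p,u)-\big(f(u)-f(p)\big)\le9\rho.$$
Thus $|f(u)-f(v)|\le|d(p,u)-d(p,v)|+9\rho$ on $B(x,L)$. Together with (3), this gives (1). So $x$ is $L$-straight, a contradiction.

**Step 2: merging disjoint families.**

Let $M\subseteq N_i$ be maximal such that no two of the families $\mathcal A_x$, $x\in M$, share a part. Merge each of these families into a single part, of diameter at most $6L$. By Step 1, each merge lowers the sum of diameters by more than $\rho$. Hence
$$\rho|M|\le\delta_i.\tag{4}$$

**Step 3: merging all the families.**

Start again from $\mathcal P$, and let $\mathcal B=\bigcup_{y\in N_i}\mathcal A_y$. By maximality of $M$, each $\mathcal A_y$ shares a part with some $\mathcal A_x$, $x\in M$. Then $d(x,y)\le6L$, so $V(\mathcal A_y)$ lies within $9L$ of $x$. We can therefore merge the parts of $\mathcal B$ into at most $|M|$ parts of diameter at most $18L$. Hence
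$$\mu(\mathcal B)-18L|M|\le\delta_i.\tag{5}$$

**Step 4: $\mu(\mathcal B)\ge\rho|N_i|$.**

For $y\in N_i$, follow a path of $U_y$ from $y$ up to its first vertex at distance at least $\rho$ from $y$. Such a path exists because $y$ is bent. The parts containing edges of this segment form a linked subfamily of $\mathcal B$ of diameter at least $\rho$. So its $\mu$-value is at least $\rho$.

Each of these parts has diameter at most $\rho$ and has a vertex within $\rho$ of $y$. The points of $N_i$ are more than $3\rho$ apart, so the subfamilies of different points are disjoint. This proves Step 4.

Finally, Step 4, (5) and (4) give
$$\rho|N_i|\le\delta_i+18L|M|\le(1+18/\eta)\,\delta_i\le19\delta_i/\eta,$$
which is (2). $\blacksquare$

## 5. Sparse Steiner oracles give light banyans

**Proposition 5.** Let $G$ be any graph, let $\varepsilon\in(0,1)$, and put $k=2^{\lceil1/\varepsilon\rceil}$. Suppose we are given a subset $(1+\varepsilon)$-spanner $\Gamma$ for $T$ and a $(k,\varepsilon)$-Steiner oracle of sparsity $\sigma\ge1$. Then, in polynomial time and with polynomially many oracle calls, we can compute a $(1+11\varepsilon)$-banyan $H$ for $T$ with
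$$w(H)=O\big(\sigma\,(k/\varepsilon)^2\log(k/\varepsilon)\big)\,w(\Gamma).$$

*Proof.* Assume $|T|\ge2$, and set $\eta=\varepsilon/(18k)$. Let $d_{\min}$ be the least distance between two terminals. Let $I$ consist of the integers from $\lceil\log_2d_{\min}\rceil$ to $\lceil\log_2w(\Gamma)\rceil$. Its size is polynomial in the input length.

For each $i\in I$, greedily choose a maximal set $N_i$ of $2^i$-bent terminals with pairwise distances greater than $3\eta2^i$. Output
$$H=\Gamma\cup\bigcup_{i\in I}O(N_i,2^{i+1}).$$
We have $w(H)\le w(\Gamma)+2\sigma\sum_i2^i|N_i|$, so Lemma 4 gives the weight bound.

We first show that $\operatorname{st}_H(S)\le(1+5\varepsilon)\operatorname{st}(S)$ for all $S\subseteq T$ with $2\le|S|\le k$. Choose $i\in I$ such that $L=2^i$ satisfies $\operatorname{st}(S)\le L<2\operatorname{st}(S)$.

*Case 1: some $x\in S$ is $L$-straight.* We have $S\subseteq B(x,L)$. Take $p$ as in (1), and list $S$ as $s_1,\dots,s_m$ in order of distance from $p$. By (1),
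$$\sum_{j<m}d(s_j,s_{j+1})\le d(p,s_m)-d(p,s_1)+18k\eta L\le d(s_1,s_m)+\varepsilon L\le(1+2\varepsilon)\operatorname{st}(S).$$
Joining consecutive terminals within $\Gamma$ costs at most $(1+\varepsilon)(1+2\varepsilon)\operatorname{st}(S)\le(1+5\varepsilon)\operatorname{st}(S)$.

*Case 2: every $s\in S$ is $L$-bent.* By maximality of $N_i$, each $s\in S$ has some $s'\in N_i$ within distance $3\eta L$. The set $S'=\{s':s\in S\}$ satisfies
$$\operatorname{st}(S')\le\operatorname{st}(S)+3k\eta L=\operatorname{st}(S)+\varepsilon L/6\le2L.$$
So $O(N_i,2L)$ connects $S'$ at cost at most $\operatorname{st}(S')+2\varepsilon L$. Joining each $s$ to $s'$ within $\Gamma$ costs at most $6k\eta L=\varepsilon L/3$ in total. Hence
$$\operatorname{st}_H(S)\le\operatorname{st}(S)+\tfrac52\varepsilon L\le(1+5\varepsilon)\operatorname{st}(S).$$

For an arbitrary $S\subseteq T$, apply (F4) with $t=\lceil1/\varepsilon\rceil$. This gives
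$$\operatorname{st}_H(S)\le\sum_j\operatorname{st}_H(S_j)\le(1+5\varepsilon)(1+\varepsilon)\operatorname{st}(S)\le(1+11\varepsilon)\operatorname{st}(S).\qquad\blacksquare$$

**Proof of Theorem 1.** Apply Proposition 5 with $\varepsilon/11$ in place of $\varepsilon$, using the spanner of (F1) and the oracle of Lemma 3. The lightness is $(k/\varepsilon)^{O_r(k)}$, where $k=2^{\lceil11/\varepsilon\rceil}$. $\blacksquare$

## 6. Banyans preserve all edge-connectivities

A *network* in $G$ is a multiset $X$ of edges, weighed with multiplicity. Let $\lambda_X(s,t)$ be the maximum number of edge-disjoint $s$–$t$ paths in $X$.

In a graph with designated terminals, the *element-connectivity* of two terminals is the maximum number of paths between them that pairwise share no edge and no non-terminal.

**(F5) Reduction lemma** [CK14]. For any edge joining two non-terminals, either deleting it or contracting it preserves the element-connectivity of all terminal pairs.

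The decomposition in the next proof is a form of hypergraph splitting-off [BCKK24]. Deriving it from (F5) follows [CCK25].

**Lemma 6.** Let $H$ be a $(1+\varepsilon)$-banyan for $T$ in any graph $G$. For every network $X$ in $G$, there is a network $X'$ in $H$ with $w(X')\le(1+\varepsilon)w(X)$ and $\lambda_{X'}(s,t)\ge\lambda_X(s,t)$ for all distinct $s,t\in T$.

*Proof.* Build a graph $J$ with terminal set $T$ and one non-terminal for each edge copy in $X$. Join each edge copy to those of its ends that lie in $T$. Join two edge copies if they share an end outside $T$. Edge-disjoint $s$–$t$ paths in $X$ give element-disjoint $s$–$t$ paths in $J$.

Apply (F5) repeatedly, discarding loops, until no two non-terminals are adjacent. The resulting graph is bipartite between terminals and non-terminals. Each remaining non-terminal represents a set $X_j$ of edge copies forming a connected subgraph, and it is adjacent only to terminals in $S_j=V(X_j)\cap T$. The sets $X_j$ are pairwise disjoint.

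For each $j$ with $|S_j|\ge2$, choose a tree $X'_j$ in $H$ that spans $S_j$ and has weight at most $(1+\varepsilon)w(X_j)$. Let $X'$ be the multiset sum of these trees. Then $w(X')\le(1+\varepsilon)w(X)$.

Let $U\subseteq V$ contain $s$ but not $t$. The bipartite graph has $\lambda_X(s,t)$ element-disjoint $s$–$t$ paths. Each of them passes from $T\cap U$ to $T\setminus U$ through a non-terminal of its own. So at least $\lambda_X(s,t)$ of the sets $S_j$ meet both sides of the cut, and each corresponding tree $X'_j$ crosses it. Menger's theorem completes the proof. $\blacksquare$

## 7. Proof of Theorem 2

We use five further results.

**(F6) Contraction decomposition** [DHK11]. For any $p\ge2$, the edges of a $K_r$-minor-free graph can be partitioned in polynomial time into $p$ classes, such that contracting any one class gives treewidth $O_r(p)$.

**(F7) Demand clustering** [BHM11]. In any graph, the demand pairs of a Steiner forest instance can be partitioned in polynomial time into sets $\mathcal D_i$, with terminal sets $T_i$, such that
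$$\sum_i\operatorname{st}(T_i)\le(4/\varepsilon+2)\,\mathrm{OPT},\qquad\sum_i\mathrm{OPT}(\mathcal D_i)\le(1+\varepsilon)\,\mathrm{OPT}.$$

**(F8) Steiner forest at bounded treewidth** [FL24, Theorem 1]. At treewidth $\tau$, Steiner forest can be $(1+\varepsilon)$-approximated in time $2^{O((\tau^2/\varepsilon)\log(\tau/\varepsilon))}N^{O(1)}$.

**(F9) MSO optimization** [ALS91]. On graphs of bounded treewidth, a linear weight function can be optimized over tuples of vertex and edge sets satisfying a fixed monadic second-order (MSO) formula, using linearly many arithmetic operations.

**(F10) The Goemans–Williamson algorithm** [GW95; see also ABHK11]. Given a root and penalties $\pi\ge0$, one can find in polynomial time a tree $F$ containing the root such that, for every tree $X$ containing the root,
$$w(F)+2\pi(V\setminus V(F))\le2w(X)+2\pi(V\setminus V(X)).$$

**The common step.** Given $T$ and $\varepsilon,\gamma\in(0,1)$, compute the banyan $H$ of Theorem 1. Apply (F6) to $H$ with $p=\lceil\beta(r,\varepsilon)/\gamma\rceil$, and let $C$ be the lightest class. Then
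$$w(C)\le\gamma\operatorname{st}(T),\qquad\operatorname{tw}(H/C)=O_r\big(\beta(r,\varepsilon)/\gamma\big).\tag{6}$$
In each part below we obtain ratio $1+O(\varepsilon)$. Rescaling $\varepsilon$ then gives the theorem.

### Steiner forest

Here we seek a lightest subgraph connecting each given demand pair. Apply (F7). For each $i$, run the common step on $T_i$ with $\gamma=\varepsilon^2$, obtaining $H_i$ and $C_i$.

Take an optimal forest for $\mathcal D_i$, and replace each of its trees by a lightest tree of $H_i$ on the same terminals. This shows that the optimum in $H_i$ is at most $(1+\varepsilon)\mathrm{OPT}(\mathcal D_i)$. The same bound then holds in $H_i/C_i$.

Solve the instance in $H_i/C_i$ by (F8), and add the edges of $C_i$ to obtain a feasible solution for $\mathcal D_i$ in $G$. The union of these solutions over all $i$ is feasible. Its weight is at most
$$\sum_i\Big((1+\varepsilon)^2\,\mathrm{OPT}(\mathcal D_i)+\varepsilon^2\operatorname{st}(T_i)\Big)\le\big((1+\varepsilon)^3+6\varepsilon\big)\,\mathrm{OPT}.$$
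By (6), the algorithm is efficient.

### $\{0,\dots,R\}$-edge-connectivity

Let $T=\{v:\operatorname{req}(v)\ge1\}$. Every solution connects $T$, so $\operatorname{st}(T)\le\mathrm{OPT}$. Run the common step with $\gamma=\varepsilon/R$. Give each vertex of $H/C$ the largest requirement among the vertices merged into it. Contraction does not decrease edge-connectivity, so by Lemma 6 this instance has optimum at most $(1+\varepsilon)\mathrm{OPT}$.

No edge is needed more than $R$ times. A solution can therefore be described by edge sets $E_1,\dots,E_R$, with cost $\sum_aw(E_a)$. It is feasible exactly when the following holds for every $j\le R$ and every vertex set $U$: if both $U$ and its complement contain a vertex of requirement at least $j$, then there are at least $j$ pairs $(e,a)$ with $e\in E_a$ crossing $U$. This is an MSO formula depending only on $R$, so (F9) solves the contracted instance exactly.

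Add $R$ copies of every edge of $C$. A cut of $H$ either contains an edge of $C$, and is then crossed at least $R$ times, or corresponds to a cut of $H/C$. So the result is feasible. Its weight is at most $(1+\varepsilon)\mathrm{OPT}+R\,w(C)\le(1+2\varepsilon)\mathrm{OPT}$.

### Prize-collecting Steiner tree

Here we seek a tree $X$ containing a given root and minimizing $w(X)+\pi(V\setminus V(X))$. For the unrooted version, try every root. Let $X$ be optimal, let $V^*=V(X)$, and put $m=\lceil1/\varepsilon\rceil$.

We first choose terminals. Let $T_0$ consist of the root. For $i=1,\dots,m+1$, run (F10) with penalties $\pi/\varepsilon$ outside $T_{i-1}$ and zero on $T_{i-1}$. Let $F_i$ be the resulting tree, and put $T_i=T_{i-1}\cup V(F_i)$. By (F10),
$$\tfrac\varepsilon2\,w(F_i)+\pi(V\setminus T_i)\le\varepsilon\,w(X)+\pi\big(V\setminus(T_{i-1}\cup V^*)\big)\le\mathrm{OPT}.$$
This implies $w(F_i)\le2\,\mathrm{OPT}/\varepsilon$ and $\pi(V\setminus T_1)\le\mathrm{OPT}$. Its first inequality also gives
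$$\pi(V^*\setminus T_{i-1})\le\pi(T_i\setminus T_{i-1})+\varepsilon\,\mathrm{OPT}.$$
Put $T=T_{m+1}$. Averaging the last inequality over $i=2,\dots,m+1$ yields $\pi(V^*\setminus T)\le2\varepsilon\,\mathrm{OPT}$. All the $F_i$ contain the root, so $\operatorname{st}(T)\le6\,\mathrm{OPT}/\varepsilon^2$.

Run the common step with $\gamma=\varepsilon^3$. The banyan $H$ contains a tree spanning $V^*\cap T$ of weight at most $(1+\varepsilon)w(X)$. This tree has objective value at most $(1+3\varepsilon)\mathrm{OPT}$.

Solve the problem exactly on $H/C$ by (F9). A merged vertex carries the sum of its penalties, and vertices outside $H$ always pay theirs. Then expand each visited merged vertex using edges of $C$. This adds at most $w(C)\le6\varepsilon\,\mathrm{OPT}$, for a total of at most $(1+9\varepsilon)\mathrm{OPT}$. $\blacksquare$
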